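\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=.9in]{geometry}

\newcommand{\real}{{\mathbb R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\Wt}{\widetilde{W}}
\newcommand{\pf}{\noindent{\bf Proof}\hspace{.1in}}
\newcommand{\qed}{\hfill\mbox{\rule{1.2mm}{3mm}}\par\vspace{.1in}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title{Optimality of the triangular vortex lattice\\ in the dilute self-dual case}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Abrikosov's problem asks whether the vortices of a type II superconductor form a triangular lattice in the ground state. At the self-dual coupling, it becomes the problem of minimizing $\int(1-|\phi|^2)^2$ on the moduli space of vortices on a flat torus. We solve the latter problem whenever the area per vortex exceeds an absolute constant. The triangular lattice is the only optimal configuration, among all arrangements of any number of vortices. We deduce crystallization theorems for the minimizers of the Ginzburg-Landau energy near the self-dual coupling.
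\end{abstract}

\section{Introduction}

\subsection{Ginzburg-Landau energy and the Abrikosov lattice}

Let $T=\real^2/\Gamma$ be a flat torus of area $|T|$, with a Hermitian line bundle of degree $N\geq1$. Let $A$ be a unitary connection with magnetic field $B$, so that $\int_TB=2\pi N$. Let $\phi$ be a section. The Ginzburg-Landau energy is
\[
E_\lambda(A,\phi)=\frac12\int_T\Bigl(|\nabla_A\phi|^2+B^2+\frac{\lambda}{4}(1-|\phi|^2)^2\Bigr).
\]
Here $\lambda=2\kappa^2$, where $\kappa$ is the Ginzburg-Landau parameter. Superconductors of type II correspond to $\lambda>1$. Since the work of Abrikosov \cite{Ab} and Kleiner, Roth and Autler \cite{KRA}, the zeros of a minimizer are expected to form a triangular lattice, if the shape of $T$ permits it. This is one of the standard crystallization problems (see \cite{BL,SS}). In this paper, we study it for $\lambda$ close to $1$ and for a small density of vortices.

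\subsubsection{Self-dual vortices}
\label{ss;selfdual}

We set $w=1-|\phi|^2$ and $\cB(A,\phi)=\bigl((\nabla_{A,1}+\sqrt{-1}\nabla_{A,2})\phi,\ B-w/2\bigr)$. The Bogomolny identity says
\begin{equation}
\label{eq;bog}
E_\lambda(A,\phi)=\pi N+\frac12\int_T|\cB(A,\phi)|^2+\frac{\lambda-1}{8}\int_Tw^2.
\end{equation}
If $\cB(A,\phi)=0$ and $\phi\not\equiv0$, the zeros of $\phi$ form an effective divisor $\nu$, which we regard as a measure. The function $u=-\log|\phi|^2$ satisfies the Taubes equation
\begin{equation}
\label{eq;taubes}
-\Delta u+F(u)=4\pi\nu,\qquad F(u):=1-e^{-u}=w.
\end{equation}
If $4\pi N<|T|$, each effective divisor of degree $N$ comes from a solution of $\cB=0$, unique up to gauge \cite{Br,GP}. It satisfies $u>0$ and $\int_Tw=4\pi N$. On $\real^2$, each finite effective divisor determines a unique solution $u$ tending to $0$ at infinity \cite{JT}. We always assume $4\pi\deg\nu<|T|$ for divisors on a torus.

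For $\lambda=1$, all positions of the vortices have the same energy. By (\ref{eq;bog}), the function which selects the positions for $\lambda$ slightly larger than $1$ is
\[
V(\nu):=\int_Tw^2.
\]
The self-dual case of Abrikosov's problem is to find the minimum of $V$.

\subsubsection{Triangular lattices}

Let $\Lambda_\ell\subset\real^2$ be the lattice generated by $(\ell,0)$ and $(\ell/2,\sqrt3\ell/2)$. Its cell has area $a_\ell=\sqrt3\ell^2/2$. Let $w_\ell$ be the periodic function $w$ of the divisor $\Lambda_\ell$, and let $V_\ell$ be the integral of $w_\ell^2$ over one cell. Let $V_\infty$ be the value of $\int w^2$ for a single vortex on $\real^2$. We identify functions and divisors on $T$ with periodic ones on $\real^2$.

\subsection{Main results}

\begin{thm}[\S\ref{ss;mainproof}]
\label{thm;A}
There is an absolute constant $\ell_0$ with the following property. Let $\ell\geq\ell_0$ and $N\geq1$, and let $T$ be any flat torus of area $Na_\ell$. Then, every effective divisor $\nu$ of degree $N$ on $T$ satisfies
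\[
V(\nu)\geq NV_\ell.
\]
Equality holds if and only if the lift of $\nu$ to $\real^2$ is congruent to $\Lambda_\ell$.
\end{thm}

The spacing $\ell$ is fixed in this statement, and no periodicity other than that of $T$ is assumed. One step of the proof holds at every density: adding a vortex always increases $V$ by at least $V_\infty$ (Proposition \ref{prop;cost}).

\subsubsection{Minimizers of the Ginzburg-Landau energy}

Fix $\ell\geq\ell_0$. We call $T=\real^2/\Gamma$ commensurate if $\Gamma\subset\Lambda_\ell$. In that case, we take $N=[\Lambda_\ell:\Gamma]$.

\begin{thm}[\S\ref{ss;fixed}]
\label{thm;B}
For each commensurate torus $T$, there exists $\lambda_T>1$ such that the following holds for $1<\lambda<\lambda_T$. Every minimizer of $E_\lambda$ is an Abrikosov lattice: up to gauge, it is periodic under a triangular lattice of spacing $\ell$, with one flux quantum in each cell.
\end{thm}

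The next theorem is uniform in the number of vortices. Let $e(\lambda,\ell)$ be the infimum of $E_\lambda/N$ over all $N$, all tori of area $Na_\ell$, and all $(A,\phi)$ of degree $N$.

\begin{thm}[\S\ref{ss;thermo}]
\label{thm;C}
As $\lambda\downarrow1$, we have
\[
e(\lambda,\ell)=\pi+\frac{\lambda-1}{8}V_\ell+o(\lambda-1).
\]
Moreover, let $\lambda_i\downarrow1$, and let $(A_i,\phi_i)$ minimize $E_{\lambda_i}$ on commensurate tori $T_i$ of arbitrary sizes. Fix $t,\epsilon>0$. Consider the points $x\in T_i$ such that, on the disc of radius $t$ around $x$, the function $1-|\phi_i|^2$ is within $L^1$-distance $\epsilon$ of a rotated and translated copy of $w_\ell$. The proportion of such points tends to $1$.
\end{thm}

These results do not settle Abrikosov's problem in all regimes. We do not treat high densities or $\lambda$ far from $1$, and we do not prove that $\lambda_T$ can be chosen independently of $T$.

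\subsubsection{Previous works}

Solutions with one vortex per cell of a given lattice were constructed at low density by Sigal and Tzaneteas \cite{ST}, and they were studied near $\lambda=1$ by Dutour \cite{Du}. The triangular lattice is optimal \emph{among lattices} for the limiting energy at high density \cite{ABN}, and for the Coulomb energy which Sandier and Serfaty derived from minimizers as $\kappa\to\infty$ \cite{SS}. The role of $V$ as the potential on the moduli space appears in the work of Stuart \cite{St}. Manton and Speight \cite{MS} computed the interaction of distant self-dual vortices by formal asymptotics.

Crystallization among all configurations was proved for sticky discs by Heitmann and Radin \cite{HR}, for a class of pair potentials by Theil \cite{Th}, and for a Wasserstein interaction by Bourne, Peletier and Theil \cite{BPT}. Theorems on pair potentials do not apply to $V$, which is defined through a nonlinear equation and couples all the vortices. To our knowledge, the triangular lattice has not previously been shown to be optimal among all configurations of many vortices at a finite value of $\kappa$.

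\subsection{Outline}

Our analysis of distant vortices adapts the method by which Mochizuki \cite{Mo}, building on Dumas and Neitzke \cite{DN}, sharpened the exponential comparison of the Hitchin metric with the semi-flat metric. One combines exact local solutions, bounds their tails at the optimal rate by Bessel functions, and applies the Stokes formula with an exact local solution of the linearized equation. The unknown global correction then drops out of the leading term. We carry this out for (\ref{eq;taubes}) in \S\ref{ss;separated}. If the vortices are at least $r$ apart, $V$ is a sum of one-body terms, pair terms of size $\sqrt r e^{-r}$, and a remainder of size $e^{-1.4r}$.

This expansion says nothing about clusters of vortices. We exclude them in \S\ref{ss;cost} by a sharp gradient estimate, proved in the manner of Modica \cite{Md}.

In \S\ref{s;global}, we add a multiple of the area to $V$ and estimate the area by overlapping discs, as in classical packing arguments \cite{FT}. This produces a pair potential with a well at the distance $\ell$. As in \cite{Th}, we control the other terms by the number of defects and the squared elongations of the edges. The remainder does have a linear term in the elongations, but the symmetry of the lattice allows us to absorb it into the pair potential. For Theorem \ref{thm;C}, we pass to translation invariant measures, following \cite{SS}.

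\section{Local estimates}

The letters $C$ and $c$ denote positive absolute constants. Let $D(x,t)$ denote the open disc with center $x$ and radius $t$. Let $K_0,K_1,I_0$ be the modified Bessel functions. We recall $(-\Delta+1)K_0(|x|)=2\pi\delta_0$.

\subsection{Radial vortices}

\subsubsection{Comparison}

On $[0,\infty]$, the function $F$ is increasing and concave, with $F(0)=0$ and $F'\leq1$. In this section, $\nu$ may have positive real weights. Subsolutions and supersolutions of (\ref{eq;taubes}) are non-negative and are understood in the sense of distributions.

\begin{lem}
\label{lem;comp}
Let $\nu_1\leq\nu_2$. Let $u_1$ be a subsolution for $\nu_1$, and let $u_2$ be a supersolution for $\nu_2$. Suppose that both are $\Gamma$-periodic, or that $u_1\to0$ at infinity. Then $u_1\leq u_2$.
\end{lem}
\pf
We have $\Delta(u_1-u_2)\geq F(u_1)-F(u_2)$, which rules out a positive maximum.
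\qed

\subsubsection{The profile and the adjoint solution}

Let $U_1$ be the solution on $\real^2$ for $\nu=\delta_0$. For $0<s\leq1$ and $\nu=s\delta_0$, the function $2sK_0$ is a subsolution and $sU_1$ is a supersolution. Let $U_s$ be the solution between them. It is radial by uniqueness, and $U_s+2s\log r$ is $C^1$ near the origin. We set
\[
W_s=F(U_s),\qquad \rho_s=e^{-U_s}.
\]
Because $(rU_s')'=rW_s>0$ and $U_s\to0$, we have $U_s'<0$. Let $\Psi_s$ be the decaying solution of
\begin{equation}
\label{eq;Psi}
(-\Delta+\rho_s)\Psi_s=\rho_sW_s.
\end{equation}
It is radial, and $0<\Psi_s<1$.

\begin{lem}
\label{lem;decay}
For any $\gamma<1$, the functions $U_s$, $W_s$, $\Psi_s$ and their derivatives are $O(e^{-\gamma r})$ at infinity. We also have $\Psi_s(0)\leq Cs$.
\end{lem}
\pf
Outside a large disc, $F(U_s)/U_s$ and $\rho_s$ are as close to $1$ as we like. Hence, multiples of $K_0(\gamma r)$ are barriers, first for $U_s$ and then for $\Psi_s$. Interior estimates give the bounds for the derivatives. The last claim follows from $(-\Delta+1)\Psi_s=\rho_sW_s+W_s\Psi_s\leq2sU_1$.
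\qed

We set
\[
j_s=-W_s/U_s'>0,\qquad \omega_s=-j_s\Psi_s'-\rho_s(\Psi_s-W_s).
\]
The equations for $U_s$ and $\Psi_s$ give
\begin{equation}
\label{eq;jomega}
-U_s''/U_s'=j_s+1/r,\qquad \omega_s=-\Psi_s''-(j_s+1/r)\Psi_s'.
\end{equation}

\begin{lem}
\label{lem;ode}
We have $j_s'>0$ and $\omega_s>0$ for $r>0$.
\end{lem}
\pf
We omit the index $s$. From $W'=\rho U'$ and (\ref{eq;jomega}), we obtain $j'=j^2+j/r-\rho$. Hence,
\[
j''=(2j+1/r)j'-j/r^2-\rho'.
\]
Because $\rho'>0$, we have $j''<0$ wherever $j'\leq0$. If $j'\leq0$ at one point, then $j$ is strictly concave and decreasing from that point on. This contradicts $j>0$.

Next, we show $\Psi'\leq0$. Otherwise, take a maximal interval on which $\Psi'>0$. It is bounded, because $\Psi$ is positive and tends to $0$. The function $r\Psi'$ vanishes at both ends, so $(r\Psi')'=r\rho(\Psi-W)$ changes from positive to negative. But $\Psi-W$ is increasing on this interval, a contradiction.

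We set $Z=r(\Psi''U'-\Psi'U'')=r|U'|\omega$. Differentiating the equations for $U$ and $\Psi$, we obtain
\[
Z'=-r\rho\,(U')^2(\Psi-W+\rho).
\]
Wherever $Z\leq0$, we have $\rho(\Psi-W)\geq-j\Psi'\geq0$, and hence $Z'<0$. Because $Z\to0$ at infinity, $Z$ is everywhere positive.
\qed

\subsection{The cost of a vortex}
\label{ss;cost}

We call the length of a shortest non-zero vector of $\Gamma$ the systole of $T$. We shall prove the following proposition in \S\ref{ss;costproof}.

\begin{prop}
\label{prop;cost}
Let $T$ have systole at least $1$. Let $\nu$ be an effective divisor, and let $p\in T$ satisfy $4\pi\deg(\nu+\delta_p)<|T|$. Let $d\in[0,\infty]$ be the distance from $p$ to the support of $\nu$. Then,
\[
V(\nu+\delta_p)\geq V(\nu)+V_\infty+c\min\{1,K_0(d)\}^2.
\]
\end{prop}

\subsubsection{Interpolation}

Let $g=\sum_{y\in p+\Gamma}2K_0(|x-y|)$. Let $u_0$ and $u_1$ be the solutions for $\nu$ and $\nu+\delta_p$. For $\nu+s\delta_p$ $(0\leq s\leq1)$, the function $u_0+sg$ is a subsolution and $(1-s)u_0+su_1$ is a supersolution. They are ordered, by Lemma \ref{lem;comp} for $s=1$. Let $u_s$ be the solution between them.

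We write $u=u_s$, $w=F(u)$ and $\rho=e^{-u}$. Let $\psi_s\geq0$ be the solution of $(-\Delta+\rho)\psi_s=\rho w$ on $T$. The operator $-\Delta+\rho$ is invertible, so the implicit function theorem shows that $u_s-u_0-sg$ is a $C^1$-function of $s$ with values in $H^2$. We have $(-\Delta+\rho)\partial_su=4\pi\delta_p$, and hence
\[
\frac{d}{ds}\int_Tw^2=2\int_T\rho w\,\partial_su=8\pi\psi_s(p).
\]
The same computation on $\real^2$ gives $\frac{d}{ds}\int W_s^2=8\pi\Psi_s(0)$. Therefore,
\begin{equation}
\label{eq;integrate}
V(\nu+\delta_p)-V(\nu)-V_\infty=8\pi\int_0^1\bigl(\psi_s(p)-\Psi_s(0)\bigr)\,ds.
\end{equation}

\subsubsection{A gradient estimate}

Let $0<s<1$. We define $\tau:T\to[0,\infty)$ by $u=U_s(\tau)$. It vanishes exactly at the sources of $u$.

\begin{lem}
\label{lem;grad}
We have $|\nabla\tau|\leq1$.
\end{lem}
\pf
We set $Q=|\nabla\tau|^2$. Let $y$ be a source, with weight $s'\geq s$. As $x\to y$, we have
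\[
|\nabla\tau|=\frac{|\nabla u|}{|U_s'(\tau)|}=(1+o(1))\frac{s'}{s}\cdot\frac{\tau}{|x-y|}.
\]
If $s'>s$, then $\tau=O(|x-y|^{s'/s})$ and $Q\to0$. If $s'=s$, then $\tau\leq|x-y|$ by Lemma \ref{lem;comp}, and $\limsup Q\leq1$. Hence, if the claim fails, $Q$ has a maximum $Q>1$ at a point which is not a source.

We set $J=j_s+1/r$, and we evaluate radial functions at $r=\tau$. Away from the sources, (\ref{eq;taubes}) and (\ref{eq;jomega}) give
\begin{equation}
\label{eq;tau}
\Delta\tau=\frac1\tau+J\,(Q-1).
\end{equation}
At the maximum, $\nabla\tau\neq0$ lies in the kernel of $\nabla^2\tau$. Because the dimension is two, $|\nabla^2\tau|^2=(\Delta\tau)^2$ there. We obtain
\[
0\geq\frac12\Delta Q=(\Delta\tau)^2+\nabla\tau\cdot\nabla\Delta\tau
=(Q-1)\bigl(Q(J^2+J')-j_s^2\bigr).
\]
By Lemma \ref{lem;ode}, $J^2+J'=j_s^2+2j_s/\tau+j_s'>j_s^2$. The right hand side is thus positive, which is a contradiction.
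\qed

\begin{cor}
\label{cor;psi}
We have $\psi_s(p)\geq\Psi_s(0)$.
\end{cor}
\pf
Note that $\rho_s(\tau)=\rho$ and $W_s(\tau)=w$. By (\ref{eq;Psi}), (\ref{eq;jomega}) and (\ref{eq;tau}),
\[
(-\Delta+\rho)\Psi_s(\tau)=\rho w-\omega_s(\tau)\bigl(1-|\nabla\tau|^2\bigr)\leq\rho w
\]
away from the sources. Because $\Psi_s(\tau)$ is Lipschitz, the inequality holds weakly on $T$. The maximum principle gives $\Psi_s(\tau)\leq\psi_s$, and $\tau(p)=0$.
\qed

\subsubsection{Proof of Proposition \ref{prop;cost}}
\label{ss;costproof}

\begin{lem}
\label{lem;psilow}
For $0<s<1$, we have $\psi_s(p)\geq c\min\{1,K_0(d)\}$.
\end{lem}
\pf
We set $h=u-sg\geq0$. Let $y$ be in the support of $\nu$. Because $u\geq u_0+sg$, Lemma \ref{lem;comp} gives $h\geq2K_0(|x-y|)$. Define $t_1$ by $2K_0(t_1)=1$.

Suppose $h(x_0)=1$. The disc $D(x_0,t_1)$ contains no point of $\nu$. On it, $\Delta h=w-sg$ is bounded in $L^4$ by an absolute constant. By the Harnack inequality and interior estimates, we have $1/2\leq h\leq2$ on $D(x_0,c)$. Thus, $\rho w\geq ce^{-g}$ on $D(x_0,c)$. Because
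\begin{equation}
\label{eq;super}
(-\Delta+1)\psi_s=\rho w+w\psi_s\geq\rho w,
\end{equation}
we obtain $\psi_s(x_0)\geq c_0$ for an absolute constant $0<c_0\leq1/2$.

On $\{h>1\}$, we have $(-\Delta+\rho)(\psi_s-c_0)=\rho(w-c_0)\geq0$. Hence, $\psi_s\geq c_0$ on $\{h\geq1\}$, which contains $D(y,t_1)$. By (\ref{eq;super}), we obtain $\psi_s\geq2c_0K_0(|x-y|)$ on $\real^2\setminus D(y,t_1)$.
\qed

By Corollary \ref{cor;psi}, the integrand in (\ref{eq;integrate}) is non-negative. By Lemma \ref{lem;decay} and Lemma \ref{lem;psilow}, it is also at least $c\min\{1,K_0(d)\}-Cs$. Integration in $s$ proves Proposition \ref{prop;cost}.
\qed

\subsection{Separated divisors}
\label{ss;separated}

From now on, $U$, $W$ and $\Psi$ denote the functions for $s=1$. Both $W$ and $\Psi$ are smooth on $\real^2$. A subscript $p$ denotes the translate centered at $p$.

\subsubsection{The pair potential}

We set $\Wt=W(1+2\Psi-2W)$ and $v=2\,\Wt*W$. We regard $v$ as a function of the radius.

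\begin{lem}
\label{lem;v}
There exists $A_0>0$ such that $(-1)^mv^{(m)}(r)=A_0\sqrt r\,e^{-r}\bigl(1+O(1/r)\bigr)$ for $m=0,1,2$.
\end{lem}
\pf
We have $U=K_0*\bigl(2\delta_0+(U-W)/2\pi\bigr)$ and $0\leq U-W\leq U^2$. The average of $K_0(|x-y|)$ over $|y|=t$ is $I_0(\min\{t,|x|\})K_0(\max\{t,|x|\})$. By Lemma \ref{lem;decay}, we obtain $U=qK_0+O(e^{-1.9r})$ for some $q>0$.

Hence, $W=qK_0+g_1$ and $\Wt=qK_0+g_2$, where $g_i$ are radial $L^2$-functions which are $O(e^{-1.8r})$ at infinity, together with their derivatives. The same average formula gives $K_0*g_i=c_iK_0+O(e^{-1.5r})$ for some $c_i\in\real$. We also have $g_1*g_2=O(e^{-1.5r})$. Both estimates hold with derivatives. The Fourier transform gives $K_0*K_0=\pi rK_1(r)$, and the claim follows.
\qed

\subsubsection{The expansion}

A set $P\subset\real^2$ is called $r$-separated if its distinct points are at distance at least $r$. For a $\Gamma$-periodic set $P$, the sum $\sum_p$ is taken over $P/\Gamma$, the inner sum $\sum_q$ is taken over $P\setminus\{p\}$, and $\#P$ is the cardinality of $P/\Gamma$. We shall prove the following proposition in \S\ref{ss;expproof}.

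\begin{prop}
\label{prop;exp}
There exists $r_0$ as follows. For any $r$-separated set $P$ with $r\geq r_0$, there are functions $w_P$ and $\cR_P$ on $\real^2$, equivariant under isometries, with the following properties.
\begin{enumerate}
\item[(i)] $|\cR_P|\leq Ce^{-1.4r}$.
\item[(ii)] If $P$ and $P'$ agree in $D(x,t)$, then $|\cR_P-\cR_{P'}|+|w_P-w_{P'}|\leq Ce^{-ct}$ at $x$.
\item[(iii)] Move each $p$ to $p+t\xi_p$, where $|\xi_p|\leq1$. While the set remains $r_0$-separated, the $m$-th derivatives of $\cR_P(x)$ and $w_P(x)$ in $t$ are bounded by constants $C_m$.
\item[(iv)] If $P$ is $\Gamma$-periodic, then $w_P$ is the function $w$ of \S{\rm\ref{ss;selfdual}}, and
\begin{equation}
\label{eq;exp}
V(P)=\#P\cdot V_\infty+\frac12\sum_p\sum_qv(|p-q|)+\int_T\cR_P.
\end{equation}
\end{enumerate}
\end{prop}

We enlarge $r_0$ so that $v>0$ on $[r_0,\infty)$.

\begin{cor}
\label{cor;remove}
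There exists $r_1\geq r_0$ as follows. Let $P$ be periodic, with minimal distance $r\geq r_1$ smaller than the systole. Let $P'$ be obtained by removing from $P/\Gamma$ a point $p$ of a closest pair. Then $V(P)\geq V(P')+V_\infty+v(r)/2$.
\end{cor}
\pf
The pair sum in (\ref{eq;exp}) decreases by at least $v(r)$. Let $d(x)$ be the distance from $p$ on $T$. By (i) and (ii), we have $|\cR_P-\cR_{P'}|\leq C\min\{e^{-1.4r},e^{-cd(x)}\}$. Its integral is $O(r^2e^{-1.4r})$, which is less than $v(r)/2$ for large $r$.
\qed

\subsubsection{The correction to the superposition}

We set
\[
\Pi=\prod_{p\in P}(1-W_p),\qquad S=\sum_{p\in P}W_p-1+\Pi,\qquad\Theta=\sum_{p\in P}\Psi_p.
\]
The function $u=\sum_{p\in P}U_p+f$ solves (\ref{eq;taubes}) if and only if
\begin{equation}
\label{eq;f}
-\Delta f+\Pi\,F(f)=S.
\end{equation}

Fix a point $x$. Let $p_1$ be a nearest point of $P$, and let $d_1\leq d_2$ be the two smallest distances from $x$ to $P$. We set $\epsilon_i=e^{-0.98d_i}$. Because $d_1+d_2\geq r$ and $d_2\geq r/2$, we have
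\begin{equation}
\label{eq;eps}
\epsilon_2\leq\epsilon_1,\qquad\epsilon_1\epsilon_2\leq e^{-0.98r},\qquad\epsilon_2\leq e^{-0.49r}.
\end{equation}
By Lemma \ref{lem;decay}, $W_{p_1}$ and $\Psi_{p_1}$ are $O(\epsilon_1)$ at $x$. The sums $\sigma=\sum_{p\neq p_1}W_p$ and $\sum_{p\neq p_1}\Psi_p$ are $O(\epsilon_2)$. Because $\prod_{p\neq p_1}(1-W_p)=1-\sigma+O(\sigma^2)$, we obtain
\begin{equation}
\label{eq;S}
S=W_{p_1}\sigma+O(\epsilon_2^2)=O(e^{-0.98r}).
\end{equation}

\begin{lem}
\label{lem;linear}
Let $\Pi/2\leq b\leq2$. For any bounded $h$, the equation $(-\Delta+b)f=h$ has a unique bounded solution, and $|f(x)|\leq C\sup_ye^{-c|x-y|}|h(y)|$.
\end{lem}
\pf
Take a non-negative $\varphi\in C_c^\infty(D(0,2))$ with $-\Delta\varphi\geq1$ on $D(0,1)$. We have $\Pi\geq c$ outside the unit discs around $P$. Hence, for a large absolute constant $M$, the function $\zeta=M+\sum_{p\in P}\varphi_p$ satisfies $(-\Delta+b)\zeta\geq1$. We set $e_x(y)=\exp\bigl(c\sqrt{1+|x-y|^2}\bigr)$. If $c$ is small, then $(-\Delta+b)(\zeta e_x)\geq e_x/2$. These barriers give existence, uniqueness and the estimate.
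\qed

By Lemma \ref{lem;linear} and the contraction principle, if $r_0$ is large, (\ref{eq;f}) has a unique small bounded solution, and
\begin{equation}
\label{eq;fbound}
|f|\leq Ce^{-0.98r}.
\end{equation}
We set $w_P=1-\Pi e^{-f}$. If $P$ is periodic, so is $f$, and we recover the solution on $T$.

\subsubsection{Stokes formula and proof of Proposition \ref{prop;exp}}
\label{ss;expproof}

The correction $f$ has the same exponential size as the pair potential, so it cannot be neglected in $w_P^2$. We remove it by adding a divergence. We set
\[
\cD=w_P^2+2\bigl(f\Delta\Theta-\Theta\Delta f\bigr),\qquad
\cR_P=\cD-\sum_{p\in P}W_p^2-\sum_{p\neq q}\Wt_pW_q,
\]
where the last sum is over ordered pairs in $P$. If $P$ is periodic, the Stokes formula gives $\int_T\cD=V(P)$. This proves (iv).

We set $w^0=1-\Pi=\sum W_p-S$ and $m=\Pi F(f)$. Then $w_P=w^0+m$ and $-\Delta f=S-m$. We obtain
\begin{equation}
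\label{eq;D}
\cD=(w^0)^2+2\Theta S+m^2+2\bigl((w^0-\Theta)m+f\Delta\Theta\bigr).
\end{equation}
By (\ref{eq;Psi}), $\Delta\Theta=\sum(1-W_p)(\Psi_p-W_p)$. Hence, the contributions of $p_1$ cancel in
\[
(w^0-\Theta)\Pi+\Delta\Theta=O(\epsilon_2).
\]
Because $m=\Pi f+O(f^2)$, the last two terms of (\ref{eq;D}) are $O(e^{-1.47r})$ by (\ref{eq;eps}) and (\ref{eq;fbound}). For the first two terms, (\ref{eq;S}) gives
\begin{align*}
(w^0)^2+2\Theta S&=\Bigl(\sum W_p\Bigr)^2+2S\sum(\Psi_p-W_p)+S^2\\
&=\Bigl(\sum W_p\Bigr)^2+2W_{p_1}(\Psi_{p_1}-W_{p_1})\sigma+O(\epsilon_1\epsilon_2^2).
\end{align*}
The last expression also equals $\sum W_p^2+\sum_{p\neq q}\Wt_pW_q$, up to $O(\epsilon_1\epsilon_2^2)$. This proves (i).

Suppose that $P$ and $P'$ agree in $D(x,t)$. At a point $y$, the explicit sums and products above differ by $O(\min\{1,e^{-c(t-|x-y|)}\})$. The difference of the two solutions of (\ref{eq;f}) satisfies a linear equation as in Lemma \ref{lem;linear}, with a right hand side of this size. Together with (\ref{eq;D}), this proves (ii).

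Finally, the derivatives in $t$ of the explicit sums and products are bounded, by Lemma \ref{lem;decay}. We differentiate (\ref{eq;f}) repeatedly and apply Lemma \ref{lem;linear}. This bounds the derivatives of $f$, and (iii) follows from (\ref{eq;D}).
\qed

\section{Global estimates}
\label{s;global}

Throughout this section, $\ell$ is larger than a suitable absolute constant $\ell_0$. We write $\Lambda=\Lambda_\ell$, $a=a_\ell$ and $v_*=v(\ell)$. A set is called separated if it is $0.99\ell$-separated.

\subsection{The main inequality}

Let $P$ be separated. Two points of $P$ are neighbours if their distance is less than $2\ell/\sqrt3$. A point $p$ is regular if it has exactly six neighbours $q$, and each of them satisfies $\bigl||p-q|-\ell\bigr|\leq1$. We define the defect of $p$ by
\[
\fd_p=\sum_{q\ \mathrm{neighbour\ of}\ p}(|p-q|-\ell)^2\quad\mbox{if $p$ is regular},\qquad\fd_p=1\quad\mbox{otherwise}.
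\]
If $P$ is periodic, let $\Omega_P\subset T$ be the complement of the discs $D(p,\ell/\sqrt3)$ $(p\in P)$. We shall prove the following theorem in \S\ref{ss;mainproof}.

\begin{thm}
\label{thm;main}
There exist $\beta>0$ and $c_\ell>0$, depending only on $\ell$, as follows. Let $T$ be any torus with systole larger than $\ell$, and let $\nu$ be an effective divisor of any degree $N$. Then, there is a separated set $P\leq\nu$ such that
\begin{equation}
\label{eq;main}
V(\nu)+\beta|T|-N(V_\ell+\beta a)\geq c_\ell\Bigl(N-\#P+\sum_p\fd_p+|\Omega_P|\Bigr).
\end{equation}
If $\nu$ is itself a separated set, we may take $P=\nu$. Moreover, $V_\ell+\beta a\to V_\infty$ as $\ell\to\infty$.
\end{thm}

\subsection{Lattice charts}

Let $H_k\subset\Lambda$ be the hexagon of points at graph distance at most $k$ from $0$. For $p\in P$ and $k\geq1$, we set
\[
\eta_k(p)^2=\sum_{q\in P,\ |q-p|\leq(k+2)\ell}\fd_q.
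\]
We say that $p$ is $k$-perfect if $\eta_k(p)\leq k^{-3}/C_0$, where $C_0>1$ is a large absolute constant. A $(k+1)$-perfect point is $k$-perfect.

\begin{lem}
\label{lem;chart}
Let $p$ be $k$-perfect, and let $p'$ be a neighbour of $p$. Apply the orientation preserving isometry which sends $p$ to $0$ and $p'$ to the positive horizontal axis. Then, there is a map $\iota:H_k\to P$, $\iota(y)=y+\xi_y$, with the following properties.
\begin{itemize}
\item $\xi_0=0$ and $|\xi_y|\leq Ck^2\eta_k(p)\leq1$. The image contains $P\cap D(0,k\ell/2)$.
\item Each edge $e$ of $H_k$ is mapped to a pair of neighbours at distance $\ell+\delta_{\iota(e)}$, where $|\delta_{\iota(e)}|\leq\eta_k(p)$.
\item $\xi_y=\sum_eA_{y,e}\delta_{\iota(e)}+O(k^3\eta_k(p)^2)$, where the vectors $A_{y,e}$ do not depend on $P$, and $\sum_e|A_{y,e}|\leq Ck^2$.
\end{itemize}
\end{lem}
\pf
At a regular point, the angles between consecutive neighbours are at least $59^\circ$, by separation. Hence, they are at most $65^\circ$. Consecutive neighbours are then within $1.08\ell$ of each other, so they are neighbours. Thus, each edge at a regular point lies in a triangle of mutual neighbours on either side.

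For each $y\in H_k$, fix a chain of $O(k)$ lattice triangles in $H_k$ from the first horizontal edge to $y$, in which consecutive triangles share an edge. We follow this chain in $P$. As long as the vertices already reached are within $k\ell+1$ of $p$, they are regular, and the sides of the next triangle have lengths $\ell+O(\eta_k(p))$.

The angles of a triangle are smooth functions of the ratios of its sides. The direction of an edge in the chain is a sum of $O(k)$ such angles, and the position of a vertex is a sum of $O(k)$ edge vectors. This gives the bound for $\xi_y$ and its linearization. If $C_0$ is large, the bound also shows inductively that the chain can be continued.

Adjacent points of $H_k$ have images at distance at most $\ell+2$, so the images are neighbours. Every point in the convex hull of $H_k$ is within $\ell/\sqrt3+1<0.99\ell$ of the image of $\iota$. Hence, the convex hull contains no other point of $P$.
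\qed

By separation, $\iota(y)$ is the only point of $P$ within distance $1$ of $y$. In particular, the charts for different $k$ are compatible.

\subsection{The many-body terms}

\subsubsection{Localization}

Fix a smooth $\chi:[0,\infty)\to[0,1]$ which equals $1$ on $[0,0.6]$ and $0$ on $[1,\infty)$. Fix a smooth $\vartheta$ with $\vartheta(t)\geq\max\{t,1/2\}$, and with $\vartheta(t)=t$ for $t\geq1$. We set
\[
\chi_p(x)=\chi(|x-p|/\ell)\Big/\vartheta\Bigl(\sum_{q\in P}\chi(|x-q|/\ell)\Bigr).
\]
Then $\sum_{p\in P}\chi_p\leq1$, with equality on each $D(p,\ell/\sqrt3)$. Let $v_0$ be the product of $v$ and a fixed smooth cut-off function of $t/\ell$, with values in $[0,1]$, which equals $1$ for $t\leq1.4\ell$ and $0$ for $t\geq1.5\ell$. For $p\in P$, we set
\[
R(p,P)=\int_{\real^2}\chi_p\cR_P+\frac12\sum_q(v-v_0)(|p-q|).
\]
By Lemma \ref{lem;v} and Proposition \ref{prop;exp}, we have $|R(p,P)|\leq Ce^{-1.3\ell}$. For any $k\geq0$, we also have
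\begin{equation}
\label{eq;Rlocal}
|R(p,P)-R(p,P')|\leq Ce^{-1.3\ell-k}
\end{equation}
if $P$ and $P'$ contain $p$ and agree in $D(p,k\ell/2)$. Indeed, we use (ii) when $k$ exceeds a large absolute constant, and the previous bound otherwise.

For periodic $P$, (\ref{eq;exp}) becomes
\begin{equation}
\label{eq;local}
V(P)=\sum_p\Bigl(V_\infty+\frac12\sum_qv_0(|p-q|)+R(p,P)\Bigr)+O\bigl(e^{-1.3\ell}|\Omega_P|\bigr).
\end{equation}
In particular, $V_\ell=V_\infty+3v_*+R(0,\Lambda)$.

We set $\delta(t)=t-\ell$ if $|t-\ell|\leq1$, and $\delta(t)=0$ otherwise.

\begin{prop}
\label{prop;many}
There is a number $b=O(e^{-1.2\ell})$, depending only on $\ell$, such that every periodic separated set satisfies
\[
\sum_pR(p,P)=\#P\cdot R(0,\Lambda)+\frac b2\sum_p\sum_q\delta(|p-q|)+O\Bigl(e^{-1.2\ell}\sum_p\fd_p\Bigr).
\]
\end{prop}

\subsubsection{Proof of Proposition \ref{prop;many}}

For displacements $\xi=(\xi_y)$ with $\xi_0=0$ and $\max|\xi_y|\leq2$, we set
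\[
P_k(\xi)=\{y+\xi_y\,|\,y\in H_k\}\cup(\Lambda\setminus H_k),\qquad
G_k(\xi)=R(0,P_k(\xi))-R(0,P_{k-1}(\xi)).
\]
Then $P_0(\xi)=\Lambda$ and $G_k(0)=0$. By (\ref{eq;Rlocal}), $|G_k|\leq Ce^{-1.3\ell-k}$.

Let $\max|\xi_y|\leq1$. By Proposition \ref{prop;exp} (iii), the $100$-th derivative of $t\mapsto G_k(t\xi)$ is $O(\ell^2)$ on $[-2,2]$. The interpolation inequality for derivatives shows that its first and second derivatives are $O(\varepsilon_k)$, where
\[
\varepsilon_k:=e^{-1.2\ell-k/2}.
\]
Hence, $G_k(\xi)$ differs by $O(\varepsilon_k\max|\xi_y|^2)$ from a linear form bounded by $C\varepsilon_k\max|\xi_y|$.

If $p$ is $k$-perfect, we substitute the displacements of Lemma \ref{lem;chart}. We obtain
\[
G_k(\xi)=\sum_{e\subset H_k}b_{k,e}\,\delta_{\iota(e)}+O\bigl(k^4\varepsilon_k\eta_k(p)^2\bigr),\qquad\sum_e|b_{k,e}|\leq Ck^2\varepsilon_k,
\]
where $b_{k,e}$ do not depend on $P$.

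Let $K(p)\in[0,\infty]$ be the supremum of the $k$ for which $p$ is $k$-perfect, with $K(p)=0$ if there is none. If $K=K(p)$ is finite, then $1\leq C(K+1)^6\eta_{K+1}(p)^2$. By (\ref{eq;Rlocal}), we obtain
\[
|R(p,P)-R(0,P_K(\xi))|\leq Ce^{-1.3\ell-K}(K+1)^6\eta_{K+1}(p)^2.
\]
We sum $G_k$ over $1\leq k\leq K(p)$, and we average over the six choices of $p'$ in Lemma \ref{lem;chart}. After averaging, the coefficients $b_{k,e}$ are invariant under the rotation by $60^\circ$, and
\begin{equation}
\label{eq;Rp}
R(p,P)=R(0,\Lambda)+\sum_{k\leq K(p)}\sum_{e\subset H_k}b_{k,e}\,\delta_{\iota_p(e)}
+O\Bigl(\sum_{k\geq1}k^6\varepsilon_k\eta_k(p)^2\Bigr).
\end{equation}
Here $\iota_p$ is any of the six charts at $p$. By separation, $\sum_p\eta_k(p)^2\leq Ck^2\sum_p\fd_p$. Hence, the sum over $p$ of the errors in (\ref{eq;Rp}) is $O(e^{-1.2\ell}\sum_p\fd_p)$.

It remains to sum the linear terms. Fix $k$ and a pair $\{q,q'\}\subset P$ with $\bigl||q-q'|-\ell\bigr|\leq1$. We compare the total coefficient of $\delta(|q-q'|)$ with $b_k:=\frac13\sum_eb_{k,e}$.

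Suppose that $q$ is $4k$-perfect. Then, every point of $P$ within $k\ell+1$ of $q$ is $k$-perfect. Its chart is obtained from a chart at $q$ by a translation and a rotation of $\Lambda$. Hence, the total coefficient is the sum of $b_{k,e}$ over the edges $e$ parallel to a fixed direction. By the rotational invariance, it equals $b_k$.

Suppose that $q$ is not $4k$-perfect. The total coefficient and $b_k$ are both $O(k^4\varepsilon_k)$, and $|\delta(|q-q'|)|\leq1\leq Ck^6\eta_{4k}(q)^2$. The sum of these discrepancies over all pairs and all $k$ is again $O(e^{-1.2\ell}\sum_p\fd_p)$. We obtain the proposition with $b=\sum_kb_k$.
\qed

\subsection{The pair terms}

Let $L(t)$ be the area of the intersection of two discs of radius $\ell/\sqrt3$ whose centers are at distance $t$. It vanishes for $t\geq2\ell/\sqrt3$, and otherwise $L'(t)=-\sqrt{4\ell^2/3-t^2}$. In particular, $L$ is convex and non-increasing. We have $\pi\ell^2/3-3L(\ell)=a$. By inclusion and exclusion,
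\begin{equation}
\label{eq;area}
|T|\geq|\Omega_P|+\sum_p\Bigl(\frac{\pi\ell^2}{3}-\frac12\sum_qL(|p-q|)\Bigr).
\end{equation}

We set
\[
\Phi(t)=v_0(t)-\beta L(t)+b\,\delta(t),\qquad\beta=-\sqrt3\,(v'(\ell)+b)/\ell.
\]
This choice gives $\Phi'(\ell)=0$. By Lemma \ref{lem;v}, as $\ell\to\infty$,
\[
\beta=(1+o(1))\sqrt3\,v_*/\ell,\qquad\beta L(\ell)\geq c\,\ell v_*,\qquad b=o(v_*).
\]

\begin{lem}
\label{lem;pair}
For any point $p$ of a separated set, $\sum_q\Phi(|p-q|)\geq6\Phi(\ell)+v_*\fd_p/30$.
\end{lem}
\pf
We first prove
\begin{equation}
\label{eq;well}
\Phi(t)\geq\Phi(\ell)+\frac{v_*}{30}\min\{1,(t-\ell)^2\}\qquad(t\geq0.99\ell).
\end{equation}
On $[0.99\ell,\ell+2]$, we have $v''\geq(e^{-2}-o(1))v_*$ and $\beta L''=O(v_*/\ell)$. Hence, $(v_0-\beta L)''\geq v_*/10$ there. Because $(v_0-\beta L)'(\ell)=-b=o(v_*)$, we obtain (\ref{eq;well}) on this interval. For $t\geq\ell+2$, we have
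\[
\Phi(t)-\Phi(\ell)\geq-v_*+\beta\bigl(L(\ell)-L(\ell+2)\bigr)=(1+o(1))v_*.
\]
This proves (\ref{eq;well}).

Points which are not neighbours of $p$ contribute non-negative terms. If $p$ has six neighbours, the lemma follows from (\ref{eq;well}). If it has fewer, we also use $\Phi(\ell)\leq-c\,\ell v_*$.

Suppose that $p$ has more than six neighbours. We set $r=0.99\ell$. Consider two points at mutual distance at least $r$, whose distances from $p$ are $t_1,t_2\in[r,t]$. The cosine of their angle at $p$ is at most $(t_1^2+t_2^2-r^2)/2t_1t_2$. This is convex in each variable, so it is at most $\max\{t/2r,\,1-r^2/2t^2\}$. Hence, the angle is at least $50^\circ$ if $t=1.17r$, and at least $54^\circ$ if $t=1.1r$.

All neighbours are within $1.17r$ of $p$, so there are exactly seven. Because $5\cdot54+2\cdot50>360$, at least two of them are farther than $1.1r=1.089\ell$ from $p$. The convexity of $L$ gives $L(1.089\ell)\leq0.43L(\ell)$. We obtain
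\[
\sum_q\Phi(|p-q|)\geq5\Phi(\ell)-0.86\,\beta L(\ell)=6\Phi(\ell)-v_*+0.14\,\beta L(\ell),
\]
which is enough.
\qed

\subsection{Proof of Theorem \ref{thm;main} and Theorem \ref{thm;A}}
\label{ss;mainproof}

Let $P$ be periodic and separated. We add $\beta$ times (\ref{eq;area}) to (\ref{eq;local}), and we apply Proposition \ref{prop;many}. Because $e^{-1.3\ell}=o(\beta)$, we obtain
\[
V(P)+\beta|T|\geq\sum_p\Bigl(V_\infty+R(0,\Lambda)+\frac{\beta\pi\ell^2}{3}+\frac12\sum_q\Phi(|p-q|)\Bigr)
-Ce^{-1.2\ell}\sum_p\fd_p+\frac\beta2|\Omega_P|.
\]
Note that $V_\infty+R(0,\Lambda)+\beta\pi\ell^2/3+3\Phi(\ell)=V_\ell+\beta a$. By Lemma \ref{lem;pair},
\begin{equation}
\label{eq;sep}
V(P)+\beta|T|-\#P\cdot(V_\ell+\beta a)\geq\frac{v_*}{100}\sum_p\fd_p+\frac\beta2|\Omega_P|.
\end{equation}

We set $\mu=V_\ell+\beta a-V_\infty$. It is positive, and $\mu=O(\ell^{3/2}e^{-\ell})$. Suppose that $\nu$ is not separated. Let $r<0.99\ell$ be the minimal distance between its points, where $r=0$ if it has a multiple point. We remove one point of a closest pair. If $r<r_1$, we apply Proposition \ref{prop;cost}. If $r\geq r_1$, we apply Corollary \ref{cor;remove}. In either case, $V$ decreases by at least
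\[
V_\infty+c\,e^{-0.99\ell}\geq V_\infty+2\mu.
\]
Hence, the left hand side of (\ref{eq;main}) decreases by at least $\mu$. We repeat the removal until the divisor is separated, and then apply (\ref{eq;sep}). This proves Theorem \ref{thm;main}.
\qed

To prove Theorem \ref{thm;A}, we pass to a finite cover of $T$ whose systole is larger than $\ell$. This does not change $V/N$. Because $|T|=Na$, the left hand side of (\ref{eq;main}) is $V(\nu)-NV_\ell$, which is therefore non-negative. If it vanishes, then $P=\nu$ and $\fd_p=0$ for all $p$. By Lemma \ref{lem;chart}, $P$ is congruent to $\Lambda$. The converse holds by the definition of $V_\ell$.
\qed

\subsection{Minimizers on a fixed torus}
\label{ss;fixed}

We prove Theorem \ref{thm;B}. Consider the Hilbert manifold of $H^1$-configurations with $\phi\not\equiv0$, modulo gauge transformations. The zero set of $\cB$ is a compact submanifold $\cM\simeq\mathrm{Sym}^N(T)$, along which the linearization of $\cB$ is surjective and elliptic modulo gauge \cite{Br,GP}. Thus, $\cM$ is a non-degenerate critical manifold of $\int|\cB|^2$.

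We apply the implicit function theorem in a translation invariant tubular neighbourhood of $\cM$. For $\lambda$ close to $1$, the critical points of $E_\lambda$ in this neighbourhood correspond bijectively to those of a translation invariant function $V^\lambda$ on $\cM$. Here $\pi N+(\lambda-1)V^\lambda/8$ is the value of $E_\lambda$ at the critical point in each normal fiber. By (\ref{eq;bog}), $V^\lambda\to V$ in $C^2(\cM)$ as $\lambda\to1$.

By (\ref{eq;bog}), minimizers satisfy
\[
\frac{4}{\lambda-1}\int_T|\cB|^2+\int_Tw^2\leq NV_\ell.
\]
They also satisfy $|\phi|\leq1$ and the Ginzburg-Landau equations. By elliptic estimates in a Coulomb gauge, any sequence of minimizers with $\lambda\downarrow1$ has a subsequence converging to a solution of $\cB=0$. The limit has $\int w=4\pi N<|T|$, so it belongs to $\cM$, and it has $V\leq NV_\ell$. By Theorem \ref{thm;A}, its divisor is congruent to $\Lambda$. After an isometry, we may assume that it is $\Lambda$.

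The displacements $\xi=(\xi_y)_{y\in\Lambda/\Gamma}$ are local coordinates of $\cM$. By Theorem \ref{thm;main} on a finite cover, $V-NV_\ell$ dominates a positive multiple of the sum of the squared elongations of the edges. Hence, a null vector of the Hessian of $V$ preserves all edge lengths to first order. It is an infinitesimal isometry of the plane, and periodicity forces it to be a translation.

Therefore, the Hessian is positive definite on the slice $\sum\xi_y=0$. For $\lambda$ close to $1$, the function $V^\lambda$ has only one critical point near $0$ on this slice. The group $\Lambda/\Gamma$ acts on the slice by translating divisors, that is, by permuting the $\xi_y$. It preserves $V^\lambda$, so it fixes this critical point. The corresponding solution is thus $\Lambda$-periodic up to gauge, and its flux in each cell is $2\pi$. This proves Theorem \ref{thm;B}.
\qed

\subsection{Minimizers on tori of arbitrary size}
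\label{ss;thermo}

\subsubsection{Entire solutions}

Let $\cX$ be the set of functions $w=F(u)$, where $u\geq0$ solves (\ref{eq;taubes}) on $\real^2$ for a locally finite effective divisor, together with the function $w\equiv1$. We use the $L^1_{\rm loc}$-topology. Let $\cX_\ell\subset\cX$ be the compact set of the rotated and translated copies of $w_\ell$.

\begin{lem}
\label{lem;compact}
Let $(A_i,\phi_i)$ be configurations on $\real^2$ such that $|\phi_i|\leq1$ and $\cB(A_i,\phi_i)\to0$ in $L^2_{\rm loc}$. Then, a subsequence of $1-|\phi_i|^2$ converges to an element of $\cX$. In particular, $\cX$ is compact.
\end{lem}
\pf
On each disc, the magnetic fields are bounded in $L^2$, so $A_i$ are bounded in $H^1$ in a Coulomb gauge. The first component of $\cB$ then bounds $\phi_i$ in $H^1$ on smaller discs. A subsequence converges strongly in $L^4$ to a solution of $\cB=0$. A diagonal argument completes the proof.
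\qed

We set $\alpha=(V_\ell+\beta a)/4\pi$. Because $V_\infty<\int W=4\pi$, we have $\alpha<1$ for large $\ell$. For a translation invariant random function, $\langle\cdot\rangle$ denotes the expectation of the integral over a unit square.

\begin{prop}
\label{prop;stat}
Every translation invariant probability measure on $\cX$ satisfies $\langle w^2-\alpha w+\beta\rangle\geq0$. Equality implies that the measure is supported on $\cX_\ell$.
\end{prop}
\pf
We may assume that the measure is ergodic. The inequality is strict for $w\equiv1$, so we exclude this case. Let $n$ be the mean density of the divisor $\nu$. The assertions below hold almost surely.

We first show $\langle w\rangle=4\pi n$. Consider $u^{(t)}(x)=t^{-2}u(tx)\geq0$ as $t\to\infty$. Because $u$ is finite almost everywhere, the ergodic theorem gives $u^{(t)}\to0$ locally in measure. The functions $u^{(t)}-|x|^2/4$ are superharmonic and locally bounded below, so the convergence holds in $L^1_{\rm loc}$. Hence, $\Delta u^{(t)}\to0$ as distributions. By (\ref{eq;taubes}) and the ergodic theorem, we obtain $4\pi n=\langle w\rangle<1$.

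Let $u_{x,k}$ be the decaying solution on $\real^2$ for the restriction of $\nu$ to $D(x,k)$. By Lemma \ref{lem;comp}, it increases as $k\to\infty$ to the smallest non-negative solution $u_{\min}\leq u$ for $\nu$. The previous paragraph also applies to $u_{\min}$. Hence, $\langle F(u_{\min})\rangle=\langle w\rangle$, and $u_{\min}=u$.

Let $T_t$ be the torus obtained from the square $Q_t=[0,t)^2$. The restriction of $\nu$ to $Q_t$ is a divisor of degree $(n+o(1))t^2$ on $T_t$. For large $t$, it determines a function $w^t$. By Lemma \ref{lem;comp}, $w^t(x)\geq F(u_{x,k}(x))$ whenever $D(x,k)\subset Q_t$. We apply the ergodic theorem to $x\mapsto w(x)-F(u_{x,k}(x))$, and then let $k\to\infty$. This gives $\int_{Q_t}(w-w^t)_+=o(t^2)$. The integrals of $w$ and $w^t$ are both $(4\pi n+o(1))t^2$. Therefore,
\begin{equation}
\label{eq;L1}
\int_{Q_t}|w-w^t|=o(t^2).
\end{equation}
Thus, $\langle w^2-\alpha w+\beta\rangle$ is the limit of $t^{-2}$ times the left hand side of (\ref{eq;main}) for $T_t$. This proves the inequality.

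Suppose that equality holds. Let $P_t$ be the separated sets given by Theorem \ref{thm;main}. The right hand side of (\ref{eq;main}) is $o(t^2)$. We have $w^t\geq w_{P_t}$, and the integral of the difference is $4\pi$ times the number of removed points. Hence, (\ref{eq;L1}) also holds with $w_{P_t}$ in place of $w^t$.

Fix $k$ and $\epsilon>0$. Outside a set of area $o(t^2)$, each point of $T_t$ is within $\ell$ of some $p\in P_t$ with $\eta_k(p)\leq\epsilon$. If $k$ is large and $\epsilon$ is then small, Lemma \ref{lem;chart} and Proposition \ref{prop;exp} (ii), (iii) show that $w_{P_t}$ is uniformly close to an element of $\cX_\ell$ on $D(p,k\ell/4)$. By the ergodic theorem, every neighbourhood of $\cX_\ell$ has probability $1$.
\qed

\subsubsection{Proof of Theorem \ref{thm;C}}

The self-dual solution with divisor $\Lambda$ shows $e(\lambda,\ell)\leq\pi+(\lambda-1)V_\ell/8$. Let $\lambda_i\downarrow1$. Let $(A_i,\phi_i)$ be configurations of degree $N_i$ on tori $T_i$ of area $N_ia$ such that
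\begin{equation}
\label{eq;upper}
E_{\lambda_i}(A_i,\phi_i)\leq N_i\Bigl(\pi+\frac{\lambda_i-1}{8}V'\Bigr)
\end{equation}
for a constant $V'\leq V_\ell$. Truncation of $|\phi_i|$ at $1$ does not increase the energy, so we may assume $|\phi_i|\leq1$.

Let $\mathbb{P}_i$ be the distribution of $1-|\phi_i|^2$ translated by a uniformly chosen point of $T_i$. By (\ref{eq;bog}), the average of $|\cB(A_i,\phi_i)|^2$ over $T_i$ tends to $0$. By Lemma \ref{lem;compact}, $\mathbb{P}_i$ concentrate in every neighbourhood of the compact set $\cX$. Hence, a subsequence converges weakly to a translation invariant probability measure on $\cX$.

For the limit, the flux condition gives $\langle w\rangle=4\pi/a$, and (\ref{eq;upper}) gives $\langle w^2\rangle\leq V'/a$. By Proposition \ref{prop;stat},
\[
0\leq\langle w^2-\alpha w+\beta\rangle\leq(V'-V_\ell)/a.
\]
Hence, $V'<V_\ell$ is impossible, which proves the first claim.

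Minimizers on commensurate tori satisfy $|\phi_i|\leq1$ and (\ref{eq;upper}) with $V'=V_\ell$. Then equality holds in Proposition \ref{prop;stat}, so every limit of $\mathbb{P}_i$ is supported on $\cX_\ell$. This proves the second claim.
\qed

\end{document}
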